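\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=1.1in]{geometry}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathrm{E}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\mmse}{\mathrm{mmse}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{\textsc{\Large The Efficiency Bound for Average Treatment Effects with Many Covariates and the Balancing Weights That Attain It}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
How precisely can average treatment effects be estimated when the number of covariates is proportional to the sample size? We derive the exact asymptotic minimax variance in nonparametric neighborhoods of the model with Gaussian covariates, a logit propensity score, and linear outcome regressions. The coefficients and the covariance matrix are unknown, and nothing is sparse. The bound is that of Hahn (1998) plus two explicit terms: a cost of balancing the covariates and a cost of not knowing the propensity score. It is attained by a doubly robust estimator whose weights balance exactly, so that its IPW, AIPW, and IPWRA versions coincide. Two classical conclusions fail. Knowing the propensity score strictly lowers the bound for the average treatment effect, and nonnegative exact balancing weights, including those of inverse probability tilting, cannot be both doubly robust and efficient.
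\end{abstract}

\section{Introduction}

Researchers who adjust for covariates must choose among many estimators. S{\l}oczy\'nski, Uysal, and Wooldridge (2025) show that much of this choice disappears when the propensity score is fitted by inverse probability tilting (IPT). The weights then balance the covariates exactly, and inverse probability weighting (IPW), augmented inverse probability weighting (AIPW), and inverse probability weighted regression adjustment (IPWRA) return the same number. But every set of exactly balancing weights has this property. The case for a particular set has to rest on robustness and precision.

With few covariates, that case is settled to first order. IPT is doubly robust, and when both working models hold it attains the efficiency bound of Hahn (1998), as do its main competitors. The choice matters most when the number of covariates $K$ is a nonnegligible fraction of the sample size $N$, and there the classical theory is silent. The propensity score cannot be estimated consistently, standard estimators lose their double robustness, and their variances exceed Hahn's bound by different amounts. It has not been known how much of this loss is unavoidable. Jiang, Mukherjee, Sen, and Sur (2025) pose efficiency in this regime as an open problem.

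In this paper, we solve that problem for the average treatment effect (ATE) and the average treatment effect on the treated (ATT) when the outcome coefficients are unrestricted. Suppose that $K/N\to\kappa$. For a treatment arm with population share $\rho$, assignment probability $p$, and unit error variance, the bound is
\[
\underbrace{\E\frac1p}_{\text{Hahn}}
\;+\;\underbrace{\frac{\kappa}{\rho-\kappa}\,\E\frac{1-p}{p}}_{\text{cost of balance}}
\;+\;\underbrace{\frac{\rho\,(e^{\omega}-1)\,\E[(1-p)^2/p]-(1-\rho)^2\omega}{\rho-\kappa}}_{\text{cost of not knowing }p}.
\]
Here $\omega$ is the variance of the noise with which the logit index of a unit can be learned from the other units. It is the unique solution of a scalar equation. We prove that no estimator does better, and we construct one that attains the bound for every $\kappa$ at which regression adjustment is feasible.

The efficient estimator keeps the form recommended by S{\l}oczy\'nski, Uysal, and Wooldridge (2025). The index is fitted by the method of moments, the weights balance exactly, and IPW, AIPW, and IPWRA agree. The moment conditions, however, are not those of IPT, and a positive fraction of the efficient weights is necessarily negative.

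We evaluate the bound at Gaussian covariates and homoskedastic errors, as is standard in this regime. As in classical efficiency theory, estimators must also work under nonparametric deviations of order $N^{-1/2}$. The optimality results concern treatment effects averaged over the covariates in the sample.

\subsection*{Literature Review}

IPT is due to Graham, Pinto, and Egel (2012). For the ATT and the logit model, it coincides with entropy balancing (Hainmueller, 2012). AIPW goes back to Robins, Rotnitzky, and Zhao (1994), and linear calibration of initial weights to Deville and S\"arndal (1992). Armstrong and Koles\'ar (2021) derive optimal weights conditional on the realized treatments, an analysis in which the propensity model plays no role.

The closest work studies particular estimators when $K/N\to\kappa$. Cattaneo, Jansson, and Newey (2018) treat linear regression. Yadlowsky (2022) observes that AIPW loses double robustness and proposes corrections for the bias and noise in the fitted logit index. Jiang et al.\ (2025) derive the inflated variance of cross-fitted AIPW. Celentano and Wainwright (2023) construct consistent estimators when $K>N$, and Chen, Liu, and Mukherjee (2024) construct root-$N$ moment estimators. McGrath, Mukherjee, Mukherjee, and Wang (2025) study variance-minimizing tuning within several families of ridge estimators of a conditional covariance. Lu (2026) finds the minimax rate for a linear regression coefficient when $K>N$. None of these papers gives a sharp variance bound over all estimators of a treatment effect. That the propensity score can matter outside classical asymptotics is a theme of Robins and Ritov (1997) and Angrist and Hahn (2004).

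We borrow several ideas. The correction of inverse logit weights for normal noise is due to McCaffrey, Lockwood, and Setodji (2013). Matching a posterior mean by a convex M-estimator follows Advani and Ganguli (2016); see also Taheri, Pedarsani, and Thrampoulidis (2020). Our leave-out analysis of a posterior is an instance of the cavity method (Talagrand, 2011; S\'aenz and Sur, 2026), with a projection argument in the style of Diaconis and Freedman (1984). Scalar equations for Bayes risks in generalized linear models with known covariance appear in Barbier et al.\ (2019). The use of the triangular group to handle an unknown covariance matrix goes back to Giri, Kiefer, and Stein (1963) and Shalaevskii (1969).

\subsection*{Plan of the Paper}

Section \ref{sec:setup} describes the model and defines $\omega$. Section \ref{sec:main} gives the bound and the efficient estimator. Section \ref{sec:impl} draws implications for known propensity scores, nonnegative weights, and difference-in-differences. Section \ref{sec:num} evaluates the bound in an example, and Section \ref{sec:concl} concludes. All proofs are in the Appendix.

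\section{Covariate Adjustment with Many Covariates}\label{sec:setup}

\subsection{The Model}

We observe a random sample $(X_i,W_i,Y_i)$, $i=1,\dots,N$. The treatment $W_i$ is binary, and $X_i$ is $1\times K$ with first entry one. We write $\mathbf X$ for the $N\times K$ covariate matrix, $N_w$ for the size of arm $w$, and
\[
Y_i=m_{W_i}(X_i)+\varepsilon_i,\qquad \E(\varepsilon_i\mid X_i,W_i)=0 .
\]
Under unconfoundedness, $m_w(x)=\E[Y(w)\mid X=x]$. The targets are
\[
\tau_{ate}=N^{-1}\sum_{i=1}^N (m_1-m_0)(X_i),\qquad
\tau_{att}=N_1^{-1}\sum_{i=1}^N W_i\,(m_1-m_0)(X_i).
\]

Fix $\alpha\in\R$ and $s,\sigma_0,\sigma_1>0$, and let $\Lambda$ be the logistic function. A \emph{reference law} for $(X,W)$ is one in which the nonconstant covariates are normal, with any mean and any nonsingular covariance matrix, and
\[
\mathrm P(W=1\mid X)=\Lambda(\eta),\qquad \eta=X\gamma\sim\mathcal N(\alpha,s^2).
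\]
Let $p_1=\Lambda(\eta)$, $p_0=1-p_1$, $J=\E(p_0p_1)$, and
\[
\rho_w=\E p_w,\qquad H_w=\E\frac1{p_w},\qquad B_w=\E\frac{(1-p_w)^2}{p_w}=H_w-2+\rho_w .
\]
These depend only on $(\alpha,s)$. We assume throughout that $K/N\to\kappa$ with $0<\kappa<\min(\rho_0,\rho_1)$.\footnote{If $\kappa>\rho_w$, arm $w$ has fewer units than covariates, and with unrestricted coefficients the ATE cannot be estimated.}

For $C<\infty$, let $\mathcal P_N(C)$ be the set of laws of $(X,W,Y)$ such that
\begin{enumerate}
\item[(i)] the $\chi^2$ divergence of the law of $(X,W)$ from some reference law is at most $C/N$;
\item[(ii)] $m_w(x)=x\beta_w+N^{-1/2}g_w(x)$, with any $\beta_w\in\R^K$ and any function $|g_w|\le C$;
\item[(iii)] $\E(\varepsilon^2\mid X,W)=\sigma_W^2$ and $\E(\varepsilon^4\mid X,W)\le C$.
\end{enumerate}
Local misspecification is what separates semiparametric from parametric efficiency. For fixed $K$, the minimax variance for $\tau_{ate}$ over such classes tends to $\sigma_1^2H_1+\sigma_0^2H_0$ as $C\to\infty$. This is Hahn's bound without the term that reflects sampling of the covariates.

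\subsection{A Scalar Problem}

Let $\eta\sim\mathcal N(\alpha,s^2)$. Given $\eta$, draw independently $W\sim\text{Bernoulli}(\Lambda(\eta))$ and a noisy index $\tilde\eta\sim\mathcal N(\eta,\omega)$. Define $\mmse(\omega)=\E\,\Var(\eta\mid W,\tilde\eta)$, and choose $\omega$ to solve
\begin{equation}\label{eq:omega}
(1-\kappa)\left(\frac1{\mmse(\omega)}-\frac1{s^2}\right)=\frac1\omega .
\end{equation}
With $\lambda=\kappa/s^2$, put
\[
\bar u=\E(\eta\mid W,\tilde\eta),\qquad z=\E\left[W-\Lambda(\eta)-\lambda(\eta-\alpha)\mid W,\tilde\eta\right].
\]

\begin{lemma}\label{lem:omega}
Equation \eqref{eq:omega} has a unique solution $\omega\in(0,\infty)$. It is continuous in $(\kappa,\alpha,s)$ and satisfies
\begin{equation}\label{eq:sandwich}
\frac{\kappa}{1-\kappa}\cdot\frac1J\;\le\;\omega\;\le\;\frac{\kappa}{1-\kappa}\cdot\frac{\rho_0\rho_1-s^2J^2}{J^2}.
\end{equation}
Moreover,
\begin{equation}\label{eq:debias}
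\tilde\eta=\bar u-\omega z+\omega(1-\kappa)(\bar u-\alpha)/s^2,
\end{equation}
and $z=\psi(W,\bar u)$ for a unique function $\psi(w,u)=S(w,u)-\lambda(u-\alpha)$ on $\{0,1\}\times\R$. The function $S$ is nonincreasing in $u$, bounded by one in absolute value, and jointly continuous in $(u,\kappa,\alpha,s)$.
\end{lemma}

\section{Efficient Estimation}\label{sec:main}

\subsection{The Efficiency Bound}

Define
\begin{equation}\label{eq:Vw}
V_w=H_w+\frac{\kappa\,(H_w-1)}{\rho_w-\kappa}+\frac{\rho_wB_w(e^\omega-1)-(1-\rho_w)^2\omega}{\rho_w-\kappa},
\end{equation}
\begin{equation}\label{eq:V}
V_{ate}=\sigma_1^2V_1+\sigma_0^2V_0,\qquad V_{att}=\frac{\sigma_1^2\rho_1+\sigma_0^2(V_0-2+\rho_0)}{\rho_1^2}.
\end{equation}
By \eqref{eq:sandwich}, $V_w\to H_w$ as $\kappa\to0$. Below, $(\tau,V)$ stands for either $(\tau_{ate},V_{ate})$ or $(\tau_{att},V_{att})$.

\begin{proposition}\label{prop:lower}
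Let $\ell\ge0$ be bounded, continuous, even, and nondecreasing on $[0,\infty)$. Then
\[
\lim_{C\to\infty}\ \liminf_{N\to\infty}\ \inf_{\tilde\tau}\ \sup_{\mathcal P_N(C)}\ \E\,\ell\big(\sqrt N(\tilde\tau-\tau)\big)\;\ge\;\E\,\ell\big(\mathcal N(0,V)\big).
\]
The infimum is over all estimators, including those that use $\alpha$, $s$, $\sigma_0$, and $\sigma_1$.
\end{proposition}

\noindent
By monotone convergence, the inequality also holds for squared error.

\subsection{Weights That Attain the Bound}

The estimator has four steps. Hats indicate that $(\kappa,\alpha,s)$ is replaced by $(K/N,\hat\alpha,\hat s)$.

\medskip\noindent\emph{Step 1.} Let SSR be the sum of squared residuals from the regression of $W_i$ on $X_i$. Choose $(\hat\alpha,\hat s)$ to minimize the distance between $\big(N_1/N,\ \mathrm{SSR}/(N-K)\big)$ and $(\rho_1,\ \rho_0\rho_1-s^2J^2)$. The minimum is over a fixed compact subset of $\R\times(0,\infty)$ that contains the true value and on which $\min(\rho_0,\rho_1)>\kappa$.

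\medskip\noindent\emph{Step 2.} Solve the moment conditions
\begin{equation}\label{eq:moments}
\sum_{i=1}^N X_i'\,\hat\psi(W_i,X_i\hat\gamma)=0,
\end{equation}
and put $\hat u_i=X_i\hat\gamma$ and $\hat z_i=\hat\psi(W_i,\hat u_i)$. By Lemma \ref{lem:omega}, these are the first-order conditions of a strongly convex program. They have a unique solution whenever $\mathbf X$ has full rank, even if the logit MLE and IPT do not exist.

\medskip\noindent\emph{Step 3.} Following \eqref{eq:debias}, compute $\hat y_i=\hat u_i-\hat\omega\hat z_i+\hat\omega(1-\hat\kappa)(\hat u_i-\hat\alpha)/\hat s^2$. Replace these values by their normal scores,
\[
y_i^*=\hat\alpha+(\hat s^2+\hat\omega)^{1/2}\,\Phi^{-1}\big(\mathrm{rank}(\hat y_i)/(N+1)\big),
\]
breaking ties by index. With $\varphi_1(y)=1+e^{-y-\omega/2}$ and $\varphi_0(y)=1+e^{y-\omega/2}$, form the initial weights
\[
\hat G_{wi}=\frac{\hat\rho_w\hat\varphi_w(y_i^*)-(2w-1)(1-\hat\rho_w)\,\hat\omega\,\hat z_i}{\hat\rho_w-\hat\kappa}.
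\]

\medskip\noindent\emph{Step 4.} Let $D_w$ be the diagonal matrix of indicators of arm $w$. For $G\in\R^N$, the calibrated weights are
\begin{equation}\label{eq:calib}
a_w[G]=D_wG+D_w\mathbf X(\mathbf X'D_w\mathbf X)^{-1}\mathbf X'(\one-D_wG).
\end{equation}
Put $\hat a_w=a_w[\hat G_w]$ and $\hat\tau=N^{-1}\sum_i\hat c_iY_i$, where $\hat c=\hat a_1-\hat a_0$ for the ATE and $\hat c=(N/N_1)(\one-\hat a_0)$ for the ATT. If an arm has deficient rank, set $\hat\tau=0$.

\medskip
The choice $G=0$ in \eqref{eq:calib} gives linear regression adjustment, which we denote by $\hat\tau_{ra}$. Let $\hat\sigma_w^2$ be the usual OLS estimate of the error variance in arm $w$, and let $\hat V=N^{-1}\sum_i\hat c_i^2\hat\sigma^2_{W_i}$.

\begin{proposition}\label{prop:upper}
\begin{enumerate}
\item[(a)] \emph{Efficiency.} For every $C$ and every sequence of laws in $\mathcal P_N(C)$,
\[
\sqrt N(\hat\tau-\tau)\to_d\mathcal N(0,V),\qquad \hat V\to_pV .
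\]
Hence Proposition \ref{prop:lower} holds with equality.
\item[(b)] \emph{Double robustness.} Assume (iii). If $m_0$ and $m_1$ are linear, then $\hat\tau$ is conditionally unbiased given any $(\mathbf X,W)$ with full rank in both arms. Its conditional variance exceeds that of $\hat\tau_{ra}$ by at most a constant times $1/N$ (times $N/N_1^2$ for the ATT). If instead $(X,W)$ follows a reference law and $m_w(x)=x\beta_w+t_w(x)$, for any functions with $\sup_N\E\,t_w(X)^2<\infty$, then $\hat\tau-\tau\to_p0$.
\item[(c)] \emph{Equivalence.} The weights satisfy $\mathbf X'\hat a_w=\mathbf X'\one$. The IPW, AIPW, and IPWRA estimators based on them, with linear outcome models, are numerically identical.
\end{enumerate}
\end{proposition}

\noindent
In (c), weighted regression is defined by its normal equations, since some weights are negative.\footnote{For the population ATE, suppose that the sampling error $\sqrt N(\tau_{ate}-\E\tau_{ate})$ is asymptotically $\mathcal N(0,V_\Delta)$. The limit in (a) holds conditionally on $(\mathbf X,W)$, so the asymptotic variance becomes $V_{ate}+V_\Delta$.}

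The proof shows what the weights look like. In arm $w$, $\hat a_{wi}$ behaves like $\varphi_w(\tilde\eta_i)$ plus independent normal noise. The function $\varphi_w$ is the only function of $\tilde\eta$ with conditional mean $1/p_w$. Step 2 makes $\tilde\eta$ as accurate as possible, and the added noise is the least that exact balance allows.

\section{Implications}\label{sec:impl}

\subsection{The Value of the Propensity Score}

Hahn (1998) showed that knowing the propensity score does not change the bound for the ATE. With many covariates it does.

\begin{proposition}\label{prop:known}
Suppose that estimators may use the coefficient $\gamma$ of the reference law. Then the exact bound is given by \eqref{eq:Vw} and \eqref{eq:V} with $\omega=0$, and it is strictly smaller than $V$. It is attained by calibrating the initial weights $N_w/\{(N_w-K)p_w\}$ as in \eqref{eq:calib}.
\end{proposition}

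\subsection{Nonnegative Weights}

The efficient weights are asymptotically unique. We state this for the treated arm; the other arm is symmetric.

\begin{proposition}\label{prop:unique}
Consider a sequence of reference laws. Let $\tilde a\in\R^N$ vanish on untreated units and depend only on $W$ and the column space of $\mathbf X$. Suppose that $\mathbf X'\tilde a=\mathbf X'\one$ with probability approaching one, that $|\tilde a|^2=O_p(N)$, and that
\begin{equation}\label{eq:weak}
N^{-1}\sum_{i=1}^N(\tilde a_i-1)\,g(\eta_i)\to_p0\quad\text{for every bounded Lipschitz }g.
\end{equation}
Then
\[
N^{-1}|\tilde a|^2=V_1+N^{-1}|\tilde a-\hat a_1|^2+o_p(1).
\]
There is a constant $c(\kappa,\alpha,s)>0$ such that, if also $\tilde a\ge0$, then $N^{-1}|\tilde a|^2\ge V_1+c+o_p(1)$.
\end{proposition}

\noindent
Condition \eqref{eq:weak} says that the weighting estimator is consistent when $m_1=g(\eta)$, which double robustness requires. Under a linear outcome model, its conditional variance is $\sigma_1^2|\tilde a|^2/N^2$. Hence, for every $\kappa>0$ and every link function with values in $(0,1)$, IPT fails to exist, fails to be doubly robust, or is inefficient. The same holds for entropy balancing.

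\subsection{Difference-in-Differences}

With two periods of panel data and conditional parallel trends, the ATT is the functional $\tau_{att}$ applied to the change in outcomes. Propositions \ref{prop:lower} and \ref{prop:upper} therefore give the bound, and an efficient estimator, among procedures based on that change. The preferred estimator of Sant'Anna and Zhao (2020) equals IPW with IPT weights (S{\l}oczy\'nski, Uysal, and Wooldridge, 2025), so the limitation in Proposition \ref{prop:unique} applies to it as well.

\section{Numerical Illustration}\label{sec:num}

Let $\alpha=0$ and $s=\sigma_0=\sigma_1=1$. Then $\rho_w=1/2$, $H_w=1+\sqrt e$, and $J\approx0.2066$. The inequalities \eqref{eq:sandwich} place $\omega(1-\kappa)/\kappa$ between about $4.84$ and $4.86$, which determines the entries of Table \ref{tab}. With one covariate for every ten observations, the smallest attainable variance is about 40 percent above Hahn's bound. More than half of the excess comes from not knowing the propensity score.

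\begin{table}[h]
\centering
\caption{Efficiency Bounds for the ATE}\label{tab}
\medskip
\begin{tabular}{lcccc}
\toprule
$\kappa$ & $0$ & $0.05$ & $0.10$ & $0.20$\\
\midrule
Propensity score known & 5.3 & 5.7 & 6.1 & 7.5\\
Propensity score unknown & 5.3 & 6.1 & 7.5 & 14.5\\
\bottomrule
\end{tabular}
\end{table}

\section{Conclusion}\label{sec:concl}

When covariates are numerous, efficiency selects an asymptotically unique set of doubly robust balancing weights. These weights preserve the equivalence of IPW, AIPW, and IPWRA, and their variance has a closed form up to one scalar. We have not determined the bound at non-Gaussian covariate laws, or when the outcome coefficients are known to be small, in which case shrinkage may help. Under a fixed nonlinear outcome regression we prove consistency but not a rate.

\section*{Appendix}

Below, $c$ and $C'$ are positive constants, $|\cdot|$ is the Euclidean norm, and $\|\cdot\|$ is the $L^2$ norm. Scalar functions act on vectors coordinatewise. We use two standard facts.

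\begin{enumerate}
\item[(F1)] Let $\mu\propto e^{-U}$ with $\nabla^2U\succeq aI$, and let $F$ be Lipschitz. Then $\Var_\mu F\le\mathrm{Lip}(F)^2/a$, and $|\nu F-\mu F|\le\mathrm{Lip}(F)\{2\,\mathrm{KL}(\nu\,|\,\mu)/a\}^{1/2}$ for every probability measure $\nu$ (Bakry, Gentil, and Ledoux, 2014).
\item[(F2)] If $\chi^2(P\,|\,P_0)\le C/N$, then $P^N(A)\le e^{C/2}P_0^N(A)^{1/2}$ for every event $A$, by Cauchy--Schwarz.
\end{enumerate}
The map $(W,\eta)\mapsto(1-W,-\eta)$ exchanges the two arms, so the lemmas treat only $w=1$ and drop the subscript. Put $h=\kappa/(\rho-\kappa)$, and let $M=D-D\mathbf X(\mathbf X'D\mathbf X)^{-1}\mathbf X'D$ be the residual projection among the treated. Then
\begin{equation}\label{eq:pyth}
a[G]=a[0]+MG,\qquad |a[G]|^2=|a[0]|^2+|MG|^2 .
\end{equation}

\paragraph{Proof of Lemma \ref{lem:omega}}
Put $x=1/\omega$ and $\mathsf v=\Var(\eta\mid W,\tilde\eta)$. The negative log density of $\eta$ given $(W,\tilde\eta)$ has second derivative $x+s^{-2}+\Lambda'$. The Brascamp--Lieb and Cram\'er--Rao inequalities give
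\begin{equation}\label{eq:BL}
x+s^{-2}<1/\mathsf v\le x+s^{-2}+\E[\Lambda'(\eta)\mid W,\tilde\eta]\le x+s^{-2}+1/4 .
\end{equation}
This also holds at $x=0$, so $\mmse(\infty)<s^2$. Equation \eqref{eq:omega} says that $q(x)=(1/\mmse-s^{-2})/x$ equals $1/(1-\kappa)$. We have $q(0+)=\infty$ and $q(\infty)=1$. Since $d\,\mmse/dx=-\E\mathsf v^2$ (Guo, Wu, Shamai, and Verd\'u, 2011),
\[
x^2\,\mmse^2\,q'(x)=x\,\E\mathsf v^2-\E\mathsf v+(\E\mathsf v)^2/s^2\le(x+s^{-2})\E\mathsf v^2-\E\mathsf v<0 .
\]
This gives existence, uniqueness, and continuity.

At the solution, $\kappa/\{(1-\kappa)\omega\}=1/\mmse-x-s^{-2}$. The right side is at most $J$, by \eqref{eq:BL} and Jensen's inequality. It is at least $J^2/(\rho_0\rho_1-s^2J^2)$, by comparison with the best linear predictor of $\eta$, because $\Cov(W,\eta)=s^2J$. This proves \eqref{eq:sandwich}.

The derivative of the log posterior density has posterior mean zero, so
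\[
\E[W-\Lambda(\eta)\mid W,\tilde\eta]=(\bar u-\alpha)/s^2+(\bar u-\tilde\eta)/\omega ,
\]
which is \eqref{eq:debias}. Since $\partial\bar u/\partial\tilde\eta=\mathsf v/\omega$, the map $\tilde\eta\mapsto\bar u$ is an increasing bijection of $\R$, continuous in the parameters. The last display therefore defines $S(W,\bar u)$, and $\partial S/\partial\bar u=s^{-2}+x-1/\mathsf v<0$. \qed

\paragraph{Weights in the scalar problem}
Let $\mathcal H$ be the $L^2$ space of the law of $\tilde\eta$ given $W=1$. For $G\in\mathcal H$, put
\[
d^\circ=\frac{W\,(G+h+c_0+c_1\bar u+c_2z)}{1+h}-1,
\]
where $(c_0,c_1,c_2)$ solves
\begin{equation}\label{eq:sys}
\E d^\circ=0,\qquad \E d^\circ\bar u=0,\qquad c_2\,\E z^2=h\,\E d^\circ z .
\end{equation}
Define $a^G=1+d^\circ+W\zeta$, where $\zeta$ is a nonnegative multiple of one fixed independent standard normal variable and
\begin{equation}\label{eq:zeta}
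\rho\,\Var\zeta=h\left\{\E d^{\circ2}-(\E d^\circ z)^2/\E z^2\right\}.
\end{equation}

\begin{lemma}\label{lem:scalar}
(a) The system \eqref{eq:sys} has a unique solution, and $G\mapsto a^G$ is continuous from $\mathcal H$ to $L^2$.

(b) For $G^*=\{\rho\varphi(\tilde\eta)-(1-\rho)\omega z\}/(\rho-\kappa)$, the weight $a^*=a^{G^*}$ equals $W(\varphi(\tilde\eta)+\zeta)$ with $\Var\zeta>0$. It satisfies $\E(a^*\mid\eta)=1$ and $\E a^{*2}=V_1$.

(c) Write $G^g=\E[g(\eta)\mid W,\tilde\eta]$. As $g$ ranges over bounded Lipschitz functions, the restrictions of $G^g$ to $W=1$ are dense in $\mathcal H$.
\end{lemma}

\begin{proof}
(a) In the homogeneous system, $(1+h)d^\circ=W(c_0+c_1\bar u+c_2z)$. Hence
\[
(1+h)\E d^{\circ2}=c_2\,\E d^\circ z=h(\E d^\circ z)^2/\E z^2\le h\,\E d^{\circ2}.
\]
So $d^\circ=0$, then $c_2=0$, and then $c_0=c_1=0$. The solution is therefore a continuous affine function of $G$.

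(b) From the definition of $z$, we have $\E z=0$ and $\E z\tilde\eta=-\kappa$. By \eqref{eq:debias} and \eqref{eq:omega},
\[
\E z\bar u=\E z\eta=(1-\kappa)-\mmse(\omega)\{1/\omega+(1-\kappa)/s^2\}=0 .
\]
Multiplying \eqref{eq:debias} by $z$ now gives $\E z^2=\kappa/\omega$.

Try $c_0=-h$, $c_1=0$, and $c_2=(1-\rho)\omega/(\rho-\kappa)$. Then $d^\circ=W\varphi(\tilde\eta)-1$, and $\E(d^\circ\mid\eta)=\Lambda(\eta)(1+e^{-\eta})-1=0$. It follows that $\E d^\circ=0$, $\E d^\circ\bar u=\E d^\circ\eta=0$, and $\E d^\circ z=\E d^\circ W=1-\rho$. So \eqref{eq:sys} holds. Next,
\[
A:=\E W\varphi(\tilde\eta)^2=\E\,\Lambda(\eta)(1+2e^{-\eta}+e^{-2\eta+\omega})=H_1+B_1(e^\omega-1).
\]
By \eqref{eq:zeta}, $\E a^{*2}=A+h\{A-1-(1-\rho)^2\omega/\kappa\}=V_1$. On $W=0$, $d^\circ=-1$ while $z$ is not constant. The two are thus not proportional, and $\Var\zeta>0$.

(c) Suppose that $G\in\mathcal H$ is orthogonal to every $G^g$. Then $\E[WG(\tilde\eta)g(\eta)]=0$ for all $g$, so $\E[G(\tilde\eta)\mid\eta]=0$. The normal location family is complete, so $G=0$.
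\end{proof}

\paragraph{A posterior distribution for the index}
Let $\mathbf Z$ be an $N\times K$ matrix with first column $\one$ and independent standard normal entries elsewhere, with rows $Z_i$. Under a reference law, the column space $\mathcal C$ of $\mathbf X$ is that of such a matrix with second column $(\eta-\alpha\one)/s$. The law of $(\mathcal C,W,\eta)$ thus depends only on $(\alpha,s)$. Call it $P_{\alpha,s}$. All our weights are functions of $(\mathcal C,W)$.

Put $\lambda_N=(K-1)/\{(N-1)s^2\}$, which tends to $\lambda$, and
\[
L(w,u)=\log(1+e^u)-wu+\lambda_N(u-\alpha)^2/2\;\ge\;0 .
\]
Let $\la\cdot\ra$ denote expectation over $u=\mathbf Z\theta\in\mathcal C$ under the density proportional to $\exp\{-\sum_iL(W_i,u_i)\}$. On $\mathcal C$, this density satisfies (F1) with $a=\lambda_N$.

Write $\mathbf Z=QR$, where $Q$ has orthonormal columns and $R$ is upper triangular with positive diagonal.

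\begin{lemma}\label{lem:prior}
There is a random $\theta^*\in\R^K$, independent of $\mathbf Z$, with the following properties. Put $\eta=\alpha\one+\mathbf Z\theta^*$, draw $W_i\sim\text{Bernoulli}(\Lambda(\eta_i))$, and call the resulting law $P^B$.

(a) The conditional law of $\eta$ given $(Q,W)$ is $\la\cdot\ra$.

(b) $\theta_1^*=O_p(N^{-1/2})$ and $|(\theta^*_2,\dots,\theta^*_K)|=s+O_p(N^{-1/2})$. The law of $(\mathcal C,W,\eta)$ under $P^B$ and the law $P_{\alpha,s}$ are mutually contiguous.

(c) Under either law, let $e\in\R^N$ be a function of $(\mathcal C,W)$ with $|e|^2=O_p(N)$, and let $g$ be Lipschitz. Then $N^{-1}e'\{g(\eta)-\la g(u)\ra\}\to_p0$.
\end{lemma}

\begin{proof}
By the Bartlett decomposition, $Q$ and the entries of $R$ are independent, with $R_{11}=\sqrt N$, $R_{jj}\sim\chi_{N-j+1}$ for $j\ge2$, and $R_{jl}\sim\mathcal N(0,1)$ for $j<l$. Take independent variables $U_j$, where $U_1\sim\mathcal N(0,1)$ and, for $j\ge2$, $U_j$ is one coordinate of a uniform unit vector in $\R^{N-j+1}$. Going from $j=K$ down to $j=1$, put
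\[
b_j^2=\lambda_N^{-1}-\sum_{l>j}\theta_l^{*2},\qquad \theta_j^*=b_jU_j\ \ (j\ge2),\qquad\theta_1^*=b_1U_1/\sqrt N .
\]
Condition on $U_l$ and row $l$ of $R$ for all $l>j$. Then $R_{jj}\theta^*_j\sim\mathcal N(0,b_j^2)$ and, independently, $\sum_{l>j}R_{jl}\theta_l^*\sim\mathcal N(0,\sum_{l>j}\theta_l^{*2})$. So $(R\theta^*)_j$ is conditionally $\mathcal N(0,\lambda_N^{-1})$. Thus $R\theta^*\sim\mathcal N(0,\lambda_N^{-1}I)$, independently of $Q$, and (a) follows from Bayes' rule.

Next, $\sum_{j\ge2}\theta_j^{*2}=\lambda_N^{-1}\{1-\prod_{j\ge2}(1-U_j^2)\}$. The product has mean $(N-K)/(N-1)$ and variance at most $\sum_{j\ge2}\E U_j^4=O(1/N)$. This gives the rates in (b). Hence $P^B$ is a mixture of laws $P_{\alpha',s'}$ with $(\alpha',s')=(\alpha,s)+O_p(N^{-1/2})$. These laws differ only in the normal distribution of the $\eta_i$, so (F2) applies in both directions and gives contiguity.

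Under $P^B$, the variable in (c) has conditional mean zero. By (F1), its conditional variance is at most $\mathrm{Lip}(g)^2|e|^2/(\lambda_NN^2)$. Contiguity transfers the conclusion to $P_{\alpha,s}$.
\end{proof}

The next lemma is the main step. Put $\bar u_i=\la u_i\ra$ and $z_i=-\la L'(W_i,u_i)\ra$, where $L'=\partial L/\partial u$.

\begin{lemma}\label{lem:cavity}
Let $g$ be bounded and Lipschitz, $G=\la g(u)\ra$, and $a=a[G]$. Write $a^g$ for $a^{G^g}$. Under any sequence of reference laws:

(a) The empirical law of $(W_i,\eta_i,\bar u_i,z_i,G_i,a_i)$ converges in probability, weakly and with second moments, to the law of $(W,\eta,\bar u,z,G^g,a^g)$.

(b) If $\chi$ is bounded and Lipschitz and $\E\,t_N(X)^2\le1$, then
\[
\limsup_N\E\Big[\Big(N^{-1}\sum_i\chi(a_i-1)\,t_N(X_i)\Big)^2\Big]\le\big\|\E[\chi(a^g-1)\mid\eta]\big\|^2 .
\]
\end{lemma}

\begin{proof}
We may take $\mathbf X=\mathbf Z$, with second column $(\eta-\alpha\one)/s$. Write $a=D(G+f)$ with $f\in\mathcal C$, and put $d=a-\one$. Let $\Pi_i$ be the law of $u_i$ under $\la\cdot\ra$, viewed as a point in the quadratic Wasserstein space, and let $O_i=(W_i,\eta_i,\Pi_i,f_i)$. The $O_i$ are exchangeable, and $\bar u_i,z_i,G_i,d_i$ are continuous functions of $O_i$, up to the vanishing difference between $\lambda_N$ and $\lambda$.

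\emph{Candidate limits.} A parameter $\vartheta$ consists of numbers $v\ge0$ and $b$, and a normal law for $(\eta,r,\xi)$ in which $\eta\sim\mathcal N(\alpha,s^2)$. Given these variables, draw $W\sim\text{Bernoulli}(\Lambda(\eta))$. With $\lambda$ in place of $\lambda_N$, define
\begin{equation}\label{eq:cand}
\begin{gathered}
\Pi(du)\propto e^{-L(W,u)}\,\mathcal N(r,v)(du),\qquad \bar u=\Pi(u),\qquad z=-\Pi(L'),\qquad G=\Pi(g),\\
f=\xi+bz-hd,\qquad d=W(G+f)-1 .
\end{gathered}
\end{equation}
The last two equations determine $f$ and $d$. Let $\mathcal Q_\vartheta$ be the law of $(W,\eta,\Pi,f)$. It is continuous in $\vartheta$.

\emph{Step 1: Removing $k$ units.} Fix $k$ and let $I=\{1,\dots,k\}$. Let $\mathcal F$ be generated by the other units, and let $\la\cdot\ra_0$ be the measure on $\theta$ obtained by omitting the terms in $I$. Put $\Gamma=\sum_{j\notin I}W_jZ_j'Z_j$. Let $\mathcal E$ be the event that $\Gamma$ and $\sum_{j\notin I}Z_j'Z_j$ have all eigenvalues in $[cN,C'N]$.

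Given $(W,\eta)$, the last $K-2$ columns of $\mathbf Z$ are standard normal. Over the treated units, the Gram matrix of the first two columns, divided by $N$, has a nonsingular limit. Project out these two columns and recall that $\kappa<\rho$. The singular value bounds for Gaussian matrices (Davidson and Szarek, 2001) give $\mathrm P(\mathcal E^c)\le e^{-cN}$ for large $N$, with constants that do not depend on $k$. The lower right block of $\Gamma^{-1}$ is conditionally inverse Wishart, so $\mathrm{tr}\,\Gamma^{-1}\to_ph$. Consequently,
\begin{equation}\label{eq:lev}
Z_i\Gamma^{-1}Z_l'=h\,1\{i=l\}+o_p(1),\qquad i,l\in I .
\end{equation}

Work on $\mathcal E$. There $\la\cdot\ra_0$ satisfies (F1) with $a=cN$. Its mode is bounded, because the potential at the mode is at most its value $O(N)$ at $\theta=0$. The mean squared distance from the mode is at most $K/(cN)$. So $|\la\theta\ra_0|\le C'$. The map
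\[
F(\theta)=\Gamma^{-1}\sum_{j\notin I}Z_j'\{1-W_jg(Z_j\theta)\}
\]
is bounded by $C'$ and is $C'$-Lipschitz. The balance equation $\mathbf Z'd=0$ gives the exact identity
\begin{equation}\label{eq:exact}
f_i=\la Z_iF(\theta)\ra-\sum_{l\in I}Z_i\Gamma^{-1}Z_l'\,d_l .
\end{equation}
Define
\[
r_i=Z_i\la\theta\ra_0,\qquad \xi_i=Z_i\la F\ra_0,\qquad v=\mathrm{tr}\,\Cov_0(\theta,\theta),\qquad b=\mathrm{tr}\,\Cov_0(F,\theta).
\]
Given $\mathcal F$, the triples $(\eta_i,r_i,\xi_i)$, $i\in I$, are i.i.d.\ normal. Their law, together with $(v,b)$, defines an $\mathcal F$-measurable parameter $\vartheta_N$ in a compact set $\Theta$ that does not depend on $k$.

Fix real numbers $\mu_i,\nu_i$, $i\in I$. Let $y(\theta)$ stack the last $K-1$ coordinates of the vectors $\mu_i(\theta-\la\theta\ra_0)+\nu_i(F(\theta)-\la F\ra_0)$. The omitted first coordinates have variance $O(1/N)$ by (F1). Also by (F1), $\Cov_0(y)\preceq C'I/N$ and $\Var_0|y|\le C'/N$. Hence $\varsigma:=\la|y|^2\ra_0\le C'$, and $\la(y'\tilde y)^2\ra_0\le C'/N$ for an independent copy $\tilde y$. Let $\mathsf z$ stack the last $K-1$ entries of $Z_1,\dots,Z_k$. Then
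\[
\E\Big[\big|\la e^{\mathrm i\,\mathsf z'y}\ra_0-e^{-\varsigma/2}\big|^2\,\Big|\,\mathcal F\Big]
=\la e^{-|y-\tilde y|^2/2}\ra_0-2e^{-\varsigma/2}\la e^{-|y|^2/2}\ra_0+e^{-\varsigma}\to0 .
\]
So, in probability, the law of $(Z_i\theta-r_i,\ Z_iF-\xi_i)_{i\in I}$ under $\la\cdot\ra_0$ approaches that of $k$ independent centered normal pairs. In each pair, the first entry has variance $v$ and the covariance is $b$. The second moments under $\la\cdot\ra_0$ are $O_p(1)$.

The measure $\la\cdot\ra$ is obtained from $\la\cdot\ra_0$ by the tilt $\prod_{i\in I}e^{-L(W_i,Z_i\theta)}$. This tilt is bounded and continuous with Gaussian decay. Its normalizing constant is bounded away from zero in probability, since the $r_i$ are tight. Therefore $\Pi_i$ is within $o_p(1)$ of the measure in \eqref{eq:cand}, and Gaussian integration by parts gives $\la Z_iF\ra=\xi_i+bz_i+o_p(1)$. By \eqref{eq:lev} and \eqref{eq:exact}, the variables $O_1,\dots,O_k$ are within $o_p(1)$ of the variables that \eqref{eq:cand} builds from $(W_i,\eta_i,r_i,\xi_i)$. Given $\mathcal F$, these are i.i.d.\ $\mathcal Q_{\vartheta_N}$.

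\emph{Step 2: Moments.} Take $k=1$. Since $L\ge0$, Jensen's inequality bounds the Kullback--Leibler divergence of $\la\cdot\ra$ from $\la\cdot\ra_0$ by
\[
\la L(W_1,Z_1\theta)\ra_0\le C'(1+r_1^2+|Z_1|^2/N).
\]
By (F1), both $|\bar u_1-r_1|$ and $|\la Z_1F\ra-\xi_1|$ are at most $C'N^{-1/2}|Z_1|$ times the square root of this bound. With $h_1=Z_1\Gamma^{-1}Z_1'\le C'|Z_1|^2/N$, identity \eqref{eq:exact} reads $(1+h_1W_1)f_1=\la Z_1F\ra-h_1(W_1G_1-1)$. Thus $\E[(\bar u_1^4+f_1^4)1_{\mathcal E}]\le C'$. Also $|z_i|\le1+\lambda_N|\bar u_i-\alpha|$. A union bound over the $N$ choices of the removed unit shows that the empirical fourth moments of $\bar u_i$, $z_i$, $f_i$, and $d_i$ are $O_p(1)$.

\emph{Step 3: The empirical law.} Let $\mathbb Q_N$ be the empirical law of the $O_i$, and let $\phi$ be bounded and Lipschitz. By exchangeability, $k^{-1}\sum_{i\le k}\phi(O_i)$ is within $C'/\sqrt k$ of $\mathbb Q_N\phi$ in $L^2$. By Step 1, it is within $C'/\sqrt k+o(1)$ of $\mathcal Q_{\vartheta_N}\phi$. Metrize weak convergence by countably many such $\phi$, and let $N\to\infty$ and then $k\to\infty$. The distance from $\mathbb Q_N$ to the compact family $\{\mathcal Q_\vartheta:\vartheta\in\Theta\}$ tends to zero in probability.

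\emph{Step 4: Identifying the limit.} Along any subsequence, there is a further one on which $\mathbb Q_N$ converges in distribution to $\mathcal Q_\vartheta$ for a possibly random $\vartheta$. Almost surely, this law has three properties.
\begin{enumerate}
\item[(P1)] $\E d=\E d\bar u=\E df=0$ and $\E z=\E z\bar u=\E zf=0$. Indeed, in the sample $\mathbf Z'd=0$ by balance and $\mathbf Z'z=0$ by integration by parts, while $\one,\bar u,f\in\mathcal C$. Step 2 supplies uniform integrability.
\item[(P2)] $\E\,\Cov_\Pi(u,L')=\kappa$. Indeed, integration by parts on the $K$-dimensional space $\mathcal C$ gives $\sum_i\Cov_{\Pi_i}(u,L')=K$, and the terms are bounded by (F1).
\item[(P3)] The conditional law of $\eta$ given $(W,\Pi,f)$ is $\Pi$. This is Lemma \ref{lem:prior}(c), applied with $e_i$ ranging over countably many bounded Lipschitz functions of $(W_i,\Pi_i,f_i)$.
\end{enumerate}
We show that these properties determine $\vartheta$. By (P2), $v>0$. Integration by parts under $\Pi$ gives $r=\bar u-vz$ and $\Cov_\Pi(u,L')=1-\Var_\Pi(u)/v$. Hence
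\begin{equation}\label{eq:var}
\E\,\Var_\Pi(u)=(1-\kappa)v .
\end{equation}
The variables $(W,\Pi,f)$ and $(W,r,\xi)$ determine each other. Cancel the logit likelihood in (P3). The law of $\eta$ given $(r,\xi)$ is then proportional to $e^{-\lambda(u-\alpha)^2/2}\mathcal N(r,v)(du)$. This normal law has variance $v_+=(1/v+\lambda)^{-1}$, so $v_+\le s^2$. It does not involve $\xi$, so $\xi=c_0+c_1r+\zeta_0$, where $\zeta_0$ is centered normal and independent of $(\eta,r,W)$.

If $v_+=s^2$, then $r$ is constant and \eqref{eq:var} says that $\mmse(\infty)=s^2$, which is false. So we may define $\omega\in(0,\infty)$ and $\tilde\eta$ by
\[
1/\omega=1/v_+-1/s^2,\qquad r/v+\lambda\alpha=\alpha/s^2+\tilde\eta/\omega .
\]
Then $(\eta,W,\tilde\eta)$ follows the scalar problem with noise variance $\omega$, and $\Pi$ is the law of $\eta$ given $(W,\tilde\eta)$. Since $1/v=1/\omega+(1-\kappa)/s^2$, equation \eqref{eq:var} is exactly \eqref{eq:omega}. By Lemma \ref{lem:omega}, this determines $\omega$, $v$, and the law of $(\eta,r)$, and $G=G^g$.

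With $c_2=b-c_1v$, equation \eqref{eq:cand} becomes $f=c_0+c_1\bar u+c_2z+\zeta_0-hd$. Solving for $d$ gives $d=d^\circ+W\zeta$ with $\zeta=\zeta_0/(1+h)$. The conditions $\E d=\E d\bar u=\E zf=0$ are the system \eqref{eq:sys}. The condition $\E df=0$ reads
\[
c_2\,\E d^\circ z+(1+h)\rho\Var\zeta-h\left(\E d^{\circ2}+\rho\Var\zeta\right)=0,
\]
which is \eqref{eq:zeta}. By Lemma \ref{lem:scalar}(a), there is a single possible $\vartheta$, say $\vartheta^g$. Together with Step 2, this proves (a).

\emph{Step 5: Proof of (b).} Take $k=2$. By Step 4 and exchangeability, $(O_1,O_2)$ converges in law to $\mathcal Q_{\vartheta^g}^{\otimes2}$. By Step 1, $\mathcal Q_{\vartheta_N}\phi$ then has limiting mean $\mathcal Q_{\vartheta^g}\phi$ and limiting variance zero for every test function $\phi$. Since $\vartheta^g$ is the only parameter with this law, $\vartheta_N\to_p\vartheta^g$.

Let $d_1^\dagger$ be the value of $d$ that \eqref{eq:cand} builds from $(W_1,\eta_1,r_1,\xi_1)$ and $\vartheta_N$. We have $\|t_N(Z_1)t_N(Z_2)\|\le1$, and $\chi$ is bounded. So the second moment in (b) equals
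\[
\E\big[\chi(d_1)\chi(d_2)t_N(Z_1)t_N(Z_2)\big]+o(1)=\E\big[\big(\E[\chi(d_1^\dagger)t_N(Z_1)\mid\mathcal F]\big)^2\big]+o(1).
\]
Split $t_N=\E(t_N\mid\eta)+\tilde t_N$. The first part contributes at most $\|\E[\chi(a^g-1)\mid\eta]\|+o_p(1)$ to the absolute value of the inner expectation, by Cauchy--Schwarz and $\vartheta_N\to_p\vartheta^g$.

For the second part, $\E[\chi(d_1^\dagger)\mid\mathcal F,Z_1]$ depends on $Z_1$ only through $\eta_1$ and the projection of its last $K-2$ entries on a plane. That plane contains the corresponding parts of $\la\theta\ra_0$ and $\la F\ra_0$; complete it at random if necessary. By rotational symmetry, it is uniformly distributed. Now take $\lfloor(K-2)/2\rfloor$ mutually orthogonal planes. The conditional expectations of $\tilde t_N$ given $\eta_1$ and each projection are orthogonal, so their squared norms sum to at most one. For a uniform plane, the expected squared norm is therefore $O(1/K)$. The second part is negligible, which proves (b).
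\end{proof}

\begin{lemma}\label{lem:feasible}
For all large $N$ and all data with $\mathbf X$ of full rank, $|\hat G|^2\le C'N$. Under any sequence of reference laws:

(a) For $G=\la g(u)\ra$ as in Lemma \ref{lem:cavity}, $N^{-1}|D(\hat G-G)|^2\to_p\|W(G^*-G^g)\|^2$.

(b) The empirical law of the $\hat a_i$ converges in probability, weakly and with second moments, to the law of $a^*$. In particular, $N^{-1}|\hat a|^2\to_pV_1$ and $\max_i|\hat a_i|=o_p(\sqrt N)$.

(c) If $\sup_N\E\,t_N(X)^2<\infty$, then $N^{-1}\sum_i(\hat a_i-1)\,t_N(X_i)\to_p0$.
\end{lemma}

\begin{proof}
The empirical exponential moments of normal scores are bounded by twice the corresponding normal moments. By \eqref{eq:moments}, $\hat z$ is the projection of the vector $\hat S(W_i,\hat u_i)$ on $\mathcal C^\perp$, so $|\hat z|^2\le N$. These two facts give the first claim.

Given $(\eta,W)$, the ratio of SSR to the sum of squared residuals of $W$ on $(\one,\eta)$ is $\text{Beta}((N-K)/2,(K-2)/2)$. Hence $\mathrm{SSR}/(N-K)\to_p\rho_0\rho_1-s^2J^2$. The two limits in Step 1 of the estimator determine $\E\Lambda(\alpha+s\nu)$ and $\E\,\nu\Lambda(\alpha+s\nu)=sJ$, where $\nu$ is standard normal. If two indices $\eta=\alpha+s\nu$ and $\eta'=\alpha'+s'\nu$ share these moments, then $\E[(\Lambda(\eta)-\Lambda(\eta'))(\eta-\eta')]=0$, so they are equal. Thus $(\hat\alpha,\hat s)$ is consistent.

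By Lemmas \ref{lem:omega} and \ref{lem:cavity}(a), $|\hat\psi(W,\bar u)-z|^2=o_p(N)$. Both $\hat z$ and $z$ are orthogonal to $\hat u-\bar u\in\mathcal C$. Strong monotonicity of $\hat\psi$ therefore gives
\[
\hat\lambda\,|\hat u-\bar u|^2\le(\hat u-\bar u)'\{\hat\psi(W,\bar u)-\hat z\}=(\hat u-\bar u)'\{\hat\psi(W,\bar u)-z\}.
\]
So $|\hat u-\bar u|^2=o_p(N)$. The slope of $\hat\psi$ is bounded by \eqref{eq:BL}, so also $|\hat z-z|^2=o_p(N)$. By \eqref{eq:debias}, the empirical law of $(W_i,\hat y_i,\hat z_i,G_i)$ converges with second moments to that of $(W,\tilde\eta,z,G^g)$.

The marginal law of $\tilde\eta$ is $\mathcal N(\alpha,s^2+\omega)$, which is also the limit for the $y_i^*$. Matching by ranks is the optimal quadratic coupling, so $|y^*-\hat y|^2=o_p(N)$. The exponential moment bound makes $\hat\varphi(y_i^*)^2$ uniformly integrable. This proves (a).

By \eqref{eq:pyth}, $|\hat a-a[G]|\le|D(\hat G-G)|$. Use Lemma \ref{lem:scalar}(c) to let $G^g\to G^*$ in $\mathcal H$, so that $a^g\to a^*$ in $L^2$. Part (b) now follows from Lemma \ref{lem:cavity}(a).

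For (c), let $\chi$ truncate at a large level. Replace $\hat a_i-1$ by $\chi(a_i[G]-1)$, controlling the error by Cauchy--Schwarz, and apply Lemma \ref{lem:cavity}(b). Since $\E(a^*\mid\eta)=1$, both the error and the bound in that lemma can be made arbitrarily small.
\end{proof}

\paragraph{Proof of Proposition \ref{prop:lower}}
We bound the Bayes risk under a prior. Fix bounded Lipschitz functions $g_0,g_1$ and a number $\varsigma>0$.

\emph{The prior.} Let $\mathcal T$ be the group of upper triangular $K\times K$ matrices with positive diagonal and $T_{11}=1$. It is solvable, hence amenable. So there are probability measures $\nu_j$ on $\mathcal T$ such that, for each $T_0\in\mathcal T$, the total variation distance between $\nu_j$ and its left translate by $T_0$ tends to zero (Bondar and Milnes, 1981). Draw independently $\theta^*$ from Lemma \ref{lem:prior}, $T\sim\nu_j$, $\beta_w\sim\mathcal N(0,\varsigma_\beta^2I)$, and $\delta_w\sim\mathcal N(0,\varsigma^2)$. Set
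\[
\mathbf X=\mathbf ZT,\qquad \eta=\alpha\one+\mathbf Z\theta^*,\qquad m_w(X_i)=X_i\beta_w+N^{-1/2}\delta_wg_w(\eta_i),
\]
with normal errors. Given the parameters, this is a random sample with normal covariates and a logit score. An affine change of the index, of size $O_p(N^{-1/2})$ by Lemma \ref{lem:prior}(b), turns it into a reference law. Since $|\Lambda(x+t)-\Lambda(x)|\le\Lambda'(x)(e^{|t|}-1)$, the $\chi^2$ divergence is $O_p(1/N)$. So the prior probability of $\mathcal P_N(C)$ tends to one as $C\to\infty$, uniformly in $j$, $\varsigma_\beta$, and large $N$. As $\ell$ is bounded, it suffices to bound the Bayes risk.

\emph{Reduction of the data.} Both arms have full rank with probability approaching one. On that event, the data consist of $\mathbf X$, $W$, the OLS coefficients $\hat\beta_w$, and the residuals $e_w=M_w\{\varepsilon+N^{-1/2}\delta_wg_w(\eta)\}$. Estimating $\tau$ is the same as estimating $\Xi=\sqrt N(\tau-\hat\tau_{ra})$. Let $c^{ra}$ be the weights of $\hat\tau_{ra}$, and let $\Delta_w=N^{-1}(\one-a_w[0])'g_w(\eta)$. Then
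\[
\Xi=\delta_1\Delta_1-\delta_0\Delta_0-N^{-1/2}c^{ra\prime}\varepsilon\quad\text{(ATE)},\qquad
\Xi=-\frac N{N_1}\delta_0\Delta_0-N^{-1/2}c^{ra\prime}\varepsilon\quad\text{(ATT)}.
\]
Neither $e_w$ nor $\Xi$ involves $\beta$ or $T$.

Fix $N$ and let $\varsigma_\beta\to\infty$. Since $\hat\beta-\beta$ does not depend on $\beta$, the vector $\hat\beta$ becomes independent of $(\mathbf X,W,e,\Xi)$ in total variation. Then let $j\to\infty$. We have $\mathbf X=\sqrt N\,Q\,(N^{-1/2}R)T$ with $N^{-1/2}R\in\mathcal T$, and $(N^{-1/2}R)T$ becomes independent of $(Q,W,e,\Xi)$ in total variation. Independent variables do not lower a Bayes risk. We may therefore assume that only $(Q,W,e_0,e_1)$ is observed, with $(Q,W,\eta)$ drawn from $P^B$.

\emph{A Gaussian approximation.} Put $G_w=\la g_w(u)\ra$. By Lemma \ref{lem:prior}(c) and uniform continuity of $\ell$, we may replace $\Delta_w$ by $\bar\Delta_w=N^{-1}(\one-a_w[0])'G_w$. Given $(Q,W)$, the term $c^{ra\prime}\varepsilon$ is normal and independent of $(e,\delta,\eta)$.

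We may also replace $g_w(\eta)$ by $G_w$ in $e_w$. To see this, condition on $(Q,W,\delta)$. The standardized residuals form a mixture of standard normal vectors shifted by
\[
x(u)=\big(\delta_wM_wg_w(u)/(\sigma_w\sqrt N)\big)_{w=0,1},\qquad u\sim\la\cdot\ra .
\]
Compare this mixture with the single shift $\bar x=\la x\ra$. Under the unshifted law, the squared $L^2$ distance between the two likelihood ratios is
\[
\la e^{x(u)'x(\tilde u)}\ra-2\la e^{x(u)'\bar x}\ra+e^{|\bar x|^2},
\]
where $\tilde u$ is an independent copy of $u$. The map $x$ is bounded, with Lipschitz constant $O(N^{-1/2})$. By (F1), both exponents have mean $|\bar x|^2$ and variance $O(1/N)$. The distance therefore tends to zero, and so does the total variation distance.

In the resulting model, the posterior of $\Xi$ is normal. With $I_w=N^{-1}|M_wG_w|^2$, its variance for the ATE is $\sum_w\sigma_w^2\mathcal V_w$, where
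\[
\mathcal V_w=N^{-1}|a_w[0]|^2+\frac{\bar\Delta_w^2}{\sigma_w^2/\varsigma^2+I_w}.
\]
For the ATT it is $(N/N_1)^2\{\sigma_1^2N_1/N+\sigma_0^2(\mathcal V_0-2+N_0/N)\}$. By Anderson's lemma, the posterior risk is at least the expected loss of a centered normal variable with this variance.

\emph{Limits.} Take $w=1$. Lemma \ref{lem:cavity} applies under $P^B$ by contiguity. With $g=0$ it gives $N^{-1}|a[0]|^2\to_pV^{ra}:=\|a^0\|^2$. By \eqref{eq:pyth}, $\bar\Delta=I-N^{-1}(a[G]-\one)'G$, and hence
\[
I\to_p\|a^g\|^2-V^{ra},\qquad \bar\Delta\to_p\|a^g\|^2-V^{ra}-\E[(a^g-1)G^g].
\]
Now $\E[(a^*-1)G^g]=\E[(a^*-1)g(\eta)]=0$, and $a^g-a^*$ vanishes on $W=0$. So
\[
|\E[(a^g-1)G^g]|\le\|a^g-a^*\|\,\|WG^g\|,
\]
which tends to zero as $G^g\to G^*$ in $\mathcal H$. Both limits above then tend to $V_1-V^{ra}\ge0$. Letting $\varsigma\to\infty$, the limit of $\mathcal V_1$ can be made at least $V_1-\epsilon$ for any $\epsilon>0$. The same holds for $w=0$. \qed

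\paragraph{Proof of Proposition \ref{prop:upper}}
Part (c) uses the algebra of S{\l}oczy\'nski, Uysal, and Wooldridge (2025). Exact balance is immediate from \eqref{eq:calib}. It makes the AIPW correction $N^{-1}(\one-\hat a_w)'\mathbf Xb$ vanish for every $b$. The weighted normal equation for the intercept gives $\hat a_w'Y=\hat a_w'\mathbf X\tilde\beta_w=\one'\mathbf X\tilde\beta_w$. For the ATT, the untreated weights $\hat a_0-D_0\one$ reproduce the treated covariate totals, and the same two steps apply.

If $m_w(x)=x\beta_w+t_w(x)$, exact balance gives
\begin{align*}
\hat\tau_{ate}-\tau_{ate}&=N^{-1}\hat c'\varepsilon+N^{-1}(\hat a_1-\one)'t_1-N^{-1}(\hat a_0-\one)'t_0,\\
\hat\tau_{att}-\tau_{att}&=N^{-1}\hat c'\varepsilon-N_1^{-1}(\hat a_0-\one)'t_0 .
\end{align*}
For (b), the first claim follows from \eqref{eq:pyth} and $|\hat G_w|^2\le C'N$. The second follows from Lemma \ref{lem:feasible}(b) and (c).

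For (a), take $t_w=N^{-1/2}g_w$. By (F2), the conclusions of Lemma \ref{lem:feasible} hold along the given sequence of laws, so the terms in $t_w$ are $o_p(N^{-1/2})$. Given $(\mathbf X,W)$, the variance of $N^{-1/2}\hat c'\varepsilon$ is $N^{-1}\sum_i\hat c_i^2\sigma_{W_i}^2$. This converges to $V$; for the ATT, use $\one'\hat a_0=N$. Since $\max_i|\hat c_i|=o_p(\sqrt N)$ and the errors have bounded fourth moments, Lyapunov's theorem applies. Finally, $\varepsilon'M_w\varepsilon/(N_w-K)$ has conditional mean $\sigma_w^2$ and conditional variance $O_p(1/N)$, and $|t_w|^2\le C^2$. So $\hat\sigma_w^2$ and $\hat V$ are consistent. \qed

\paragraph{Proof of Proposition \ref{prop:known}}
Replace $\la\cdot\ra$ and $\la\cdot\ra_0$ by the point mass at the true coefficient, so that $G=g(\eta)$. In the proof of Lemma \ref{lem:cavity}, we then have $r=\eta$ and $v=b=0$. Identity \eqref{eq:exact}, the moment bounds, and Steps 3 and 5 apply as before.

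In Step 4, normal regression gives $\xi=c_0+c_1\eta+\zeta_0$. The balance equations $\E d=\E d\eta=\E df=0$ determine $(c_0,c_1)$ and give $d=d^\circ+W\zeta$, where
\[
d^\circ=\frac{W(G+h+c_0+c_1\eta)}{1+h}-1,\qquad\rho\Var\zeta=h\,\E d^{\circ2}.
\]
For $G^*=(1+h)/\Lambda(\eta)$, the solution is $d^\circ=W/\Lambda(\eta)-1$. So $\E(a^*\mid\eta)=1$ and $\E a^{*2}=H_1+h(H_1-1)$.

Bounded Lipschitz functions of $\eta$ are dense in $L^2$. Lemma \ref{lem:feasible}(a) holds for the stated initial weights by the law of large numbers. The proofs of its parts (b) and (c), and of Proposition \ref{prop:upper}(a), then apply. For the lower bound, fix one reference law and put priors only on $\beta$ and $\delta$. After the reduction in $\beta$, the model is exactly the Gaussian one in the proof of Proposition \ref{prop:lower}, and the limits are computed in the same way.

The last term in \eqref{eq:Vw} is positive, because $e^\omega-1>\omega$ and $\rho_wB_w\ge(1-\rho_w)^2$ by Cauchy--Schwarz. \qed

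\paragraph{Proof of Proposition \ref{prop:unique}}
The vector $e=\tilde a-\hat a$ is supported on the treated and orthogonal to $\mathcal C$, so $e'\hat a=e'\hat G$. By Lemmas \ref{lem:scalar}(c) and \ref{lem:feasible}(a), replacing $\hat G$ by $\la g(u)\ra$ for a suitable $g$ changes $N^{-1}e'\hat G$ arbitrarily little. By Lemma \ref{lem:prior}(c), $N^{-1}e'\la g(u)\ra=N^{-1}e'g(\eta)+o_p(1)$. This tends to zero by \eqref{eq:weak} and Lemma \ref{lem:feasible}(c). Hence $|\tilde a|^2=|\hat a|^2+|e|^2+o_p(N)$.

If $\tilde a\ge0$, then $N^{-1}|e|^2\ge N^{-1}\sum_i\min(\hat a_i,0)^2\to_p\E\min(a^*,0)^2$. The limit is positive because $\zeta$ is a nondegenerate normal variable, by Lemma \ref{lem:scalar}(b). \qed

\section*{References}
\small
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=0pt\parsep=1pt}
\item Advani, M., and S. Ganguli (2016): ``An Equivalence between High Dimensional Bayes Optimal Inference and M-Estimation,'' arXiv:1609.07060.
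\item Angrist, J., and J. Hahn (2004): ``When to Control for Covariates? Panel Asymptotics for Estimates of Treatment Effects,'' \emph{Review of Economics and Statistics}, 86, 58--72.
\item Armstrong, T. B., and M. Koles\'ar (2021): ``Finite-Sample Optimal Estimation and Inference on Average Treatment Effects under Unconfoundedness,'' \emph{Econometrica}, 89, 1141--1177.
\item Bakry, D., I. Gentil, and M. Ledoux (2014): \emph{Analysis and Geometry of Markov Diffusion Operators}, Springer.
\item Barbier, J., F. Krzakala, N. Macris, L. Miolane, and L. Zdeborov\'a (2019): ``Optimal Errors and Phase Transitions in High-Dimensional Generalized Linear Models,'' \emph{PNAS}, 116, 5451--5460.
\item Bondar, J. V., and P. Milnes (1981): ``Amenability: A Survey for Statistical Applications of Hunt--Stein and Related Conditions on Groups,'' \emph{Z. Wahrscheinlichkeitstheorie verw. Gebiete}, 57, 103--128.
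\item Cattaneo, M. D., M. Jansson, and W. K. Newey (2018): ``Inference in Linear Regression Models with Many Covariates and Heteroscedasticity,'' \emph{Journal of the American Statistical Association}, 113, 1350--1361.
\item Celentano, M., and M. J. Wainwright (2023): ``Challenges of the Inconsistency Regime: Novel Debiasing Methods for Missing Data Models,'' arXiv:2309.01362.
\item Chen, X., L. Liu, and R. Mukherjee (2024): ``Method-of-Moments Inference for GLMs and Doubly Robust Functionals under Proportional Asymptotics,'' arXiv:2408.06103.
\item Davidson, K. R., and S. J. Szarek (2001): ``Local Operator Theory, Random Matrices and Banach Spaces,'' in \emph{Handbook of the Geometry of Banach Spaces}, Vol.~1, North-Holland.
\item Deville, J.-C., and C.-E. S\"arndal (1992): ``Calibration Estimators in Survey Sampling,'' \emph{Journal of the American Statistical Association}, 87, 376--382.
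\item Diaconis, P., and D. Freedman (1984): ``Asymptotics of Graphical Projection Pursuit,'' \emph{Annals of Statistics}, 12, 793--815.
\item Giri, N., J. Kiefer, and C. Stein (1963): ``Minimax Character of Hotelling's $T^2$ Test in the Simplest Case,'' \emph{Annals of Mathematical Statistics}, 34, 1524--1535.
\item Graham, B. S., C. C. de X. Pinto, and D. Egel (2012): ``Inverse Probability Tilting for Moment Condition Models with Missing Data,'' \emph{Review of Economic Studies}, 79, 1053--1079.
\item Guo, D., Y. Wu, S. Shamai, and S. Verd\'u (2011): ``Estimation in Gaussian Noise: Properties of the Minimum Mean-Square Error,'' \emph{IEEE Transactions on Information Theory}, 57, 2371--2385.
\item Hahn, J. (1998): ``On the Role of the Propensity Score in Efficient Semiparametric Estimation of Average Treatment Effects,'' \emph{Econometrica}, 66, 315--331.
\item Hainmueller, J. (2012): ``Entropy Balancing for Causal Effects,'' \emph{Political Analysis}, 20, 25--46.
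\item Jiang, K., R. Mukherjee, S. Sen, and P. Sur (2025): ``A New Central Limit Theorem for the Augmented IPW Estimator: Variance Inflation, Cross-Fit Covariance and Beyond,'' \emph{Annals of Statistics}; arXiv:2205.10198.
\item Lu, J. (2026): ``Optimal Linear Functional Estimation for Proportionally High-Dimensional Linear Models,'' arXiv:2610.06875.
\item McCaffrey, D. F., J. R. Lockwood, and C. M. Setodji (2013): ``Inverse Probability Weighting with Error-Prone Covariates,'' \emph{Biometrika}, 100, 671--680.
\item McGrath, S., D. Mukherjee, R. Mukherjee, and Z. J. Wang (2025): ``Optimal Nuisance Function Tuning for Estimating a Doubly Robust Functional under Proportional Asymptotics,'' arXiv:2509.25536.
\item Robins, J. M., and Y. Ritov (1997): ``Toward a Curse of Dimensionality Appropriate (CODA) Asymptotic Theory for Semi-Parametric Models,'' \emph{Statistics in Medicine}, 16, 285--319.
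\item Robins, J. M., A. Rotnitzky, and L. P. Zhao (1994): ``Estimation of Regression Coefficients When Some Regressors Are Not Always Observed,'' \emph{Journal of the American Statistical Association}, 89, 846--866.
\item S\'aenz, M., and P. Sur (2026): ``Characterizing Finite-Dimensional Posterior Marginals in High-Dimensional GLMs via Leave-One-Out,'' arXiv:2601.00091.
\item Sant'Anna, P. H. C., and J. Zhao (2020): ``Doubly Robust Difference-in-Differences Estimators,'' \emph{Journal of Econometrics}, 219, 101--122.
\item Shalaevskii, O. V. (1969): ``Minimax Character of Hotelling's $T^2$-Test. I,'' \emph{Zapiski Nauchnykh Seminarov LOMI}, 13, 138--182.
\item S{\l}oczy\'nski, T., S. D. Uysal, and J. M. Wooldridge (2025): ``Covariate Balancing and the Equivalence of Weighting and Doubly Robust Estimators of Average Treatment Effects,'' arXiv preprint, first posted October 2023.
\item Taheri, H., R. Pedarsani, and C. Thrampoulidis (2020): ``Sharp Asymptotics and Optimal Performance for Inference in Binary Models,'' arXiv:2002.07284.
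\item Talagrand, M. (2011): \emph{Mean Field Models for Spin Glasses}, Vol.~I, Springer.
\item Yadlowsky, S. (2022): ``Explaining Practical Differences between Treatment Effect Estimators with High Dimensional Asymptotics,'' arXiv:2203.12538.
\end{list}

\end{document}
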